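\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\dn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{Tchakaloff's Theorem with equal weights on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every translation invariant space of dimension $M$ of functions on a torus, and every $N\geq CM$, we prove that there is an exact cubature formula for Haar measure with $N$ distinct nodes and equal weights. Here $C$ is an absolute constant. In particular, for any $M$ positive integers there are $O(M)$ points on the unit circle whose power sums with these exponents all vanish. The order $M$ is optimal. This replaces the quadratic bound of Kane and proves his conjecture for tori.
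\end{abstract}
\maketitle

Tchakaloff's Theorem provides cubature formulas with few nodes, but it does not let us prescribe their weights. This paper is about the number of nodes that is needed when all weights have to be equal:

\begin{definition}
Let $\mu$ be a probability measure on a space $X$, and let $W$ be a vector space of integrable functions of finite dimension $M$. A \emph{design of size $N$} for $W$ consists of points $x_1,\dots,x_N\in X$ such that
\[
\int_X f\,d\mu=\frac1N\sum_{j=1}^N f(x_j)\qquad\text{for all }f\in W.
\]
\end{definition}

With arbitrary positive weights $M$ nodes suffice. This is due to Tchakaloff \cite{Tch} and Richter \cite{Ric}; Bayer and Teichmann \cite{BT} give a short proof by convexity. Convexity does not produce equal weights. Seymour and Zaslavsky \cite{SZ} showed that designs of all large sizes exist for continuous functions on a path-connected space when $\mu$ has full support. For an invariant space of mean zero functions on a path-connected homogeneous space, with $M>1$, Kane \cite{Kane} obtained every size $N>M(M-1)$, and he conjectured that $O(M)$ nodes suffice. He singled out the circle, where the conjecture asks for $O(M)$ unimodular numbers with $M$ prescribed power sums equal to zero \cite[Section 5.2]{Kane}. We know of no published improvement of the quadratic bound that depends on $M$ alone.

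The optimal order is known for complete spaces of polynomials of a given degree: see Bondarenko, Radchenko and Viazovska \cite{BRV} for spheres, and Gilboa and Peled \cite{GP} for doubling weights on the circle. On a torus, lattice rules give designs of prime size $N>M$, but only if $N$ divides none of the nonzero frequencies (compare \cite{CKN}). For arbitrary invariant spaces, Neumayer, Sch\"afer and Ullrich \cite{NSU} obtain $O(M\log M)$ nodes with almost equal weights.

We prove the conjecture for the circle in Theorem \ref{circle} and for all tori in Theorem \ref{torus}. The difficulty is that the frequencies may live on arbitrarily many scales, and a displacement that corrects a low frequency scrambles all higher ones. We therefore replace the nodes by smooth probability densities and shrink them step by step, keeping the formula exact. A step is possible as long as the Christoffel function is small on the supports. The main point is that the steps can be chosen so that the increments of this function are summable over all scales.

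We need two recent results from discrepancy theory. For a probability density $p\in W^{1,1}(\R^n)$ let $\mathcal J(p)=\int\nabla p\,\nabla p^{T}/p$ be its Fisher information matrix.
\begin{itemize}
\item[(F1)] Let $K=-K\subset\R^n$ be open and convex, let $p$ vanish outside $K$, and let $\mathcal J(p)$ be finite. If finitely many vectors $a_i$ satisfy $a_i^T\mathcal J(p)a_i<1/9$, then some signed sum $\sum\pm a_i$ lies in $K$.
\item[(F2)] There are absolute constants $c_1,C_1>0$ with the following property. If real symmetric matrices $A_1,\dots,A_n$ satisfy $\|\sum A_i^2\|\le c_1$, then the set $\{z:\|\sum z_iA_i\|<1\}$ carries a density $p\in W^{1,1}(\R^n)$ with $\mathcal J(p)_{ii}\le1/100+C_1\|A_i\|_{\HS}^2$ for all $i$.
\end{itemize}
These are Proposition 3.2 and Lemma 3.3 (with $t=10$) of Akbas and Sra \cite{AS}. The first is a form of the theorem by which Guo, Fang and Lu \cite{GFL} proved the Koml\'os conjecture; see also \cite{KL}. We combine them with the observation that constraints of small variance cost almost nothing.

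\begin{lemma}\label{round}
There is $c_0>0$ with the following property. Let $A_1,\dots,A_n$ be real symmetric matrices and $(L_\iota)$ a family of linear maps from $\R^n$ to Hilbert spaces. Assume that, for all $i$ and $\iota$, the numbers
\begin{equation}\label{four}
\Big\|\sum_i A_i^2\Big\|,\qquad\|A_i\|_{\HS},\qquad\|L_\iota\|_{\HS},\qquad\sum_\iota\|L_\iota\|_{\HS}^{10}\,|L_\iota e_i|^2
\end{equation}
are at most $c_0$. Then for every $\theta\in[-1,1]^n$ there is $z\in\{-1,1\}^n-\theta$ such that $\|\sum z_iA_i\|\le1$ and $|L_\iota z|\le1$ for all $\iota$.
\end{lemma}

\begin{proof}
There are finitely many candidates for $z$, so we may take the family finite. The assumptions pass to subsets of the coordinates. Rounding the binary digits of $\theta$ one at a time, as in \cite{LSV}, therefore reduces the claim to $\theta=0$. This costs a factor $2$, which we absorb in $c_0$.

The function $\psi(y)=(1-(2|y|-1)_+^3)_+^3$ is even, log-concave and of class $C^2$. Moreover, $\psi\nabla^2\log\psi$ is bounded for $|y|<1$ and vanishes for $|y|\le1/2$. Let $p'$ be the density proportional to $e^{-|z|^2/200}\prod_\iota\psi(L_\iota z)$, and let $\mathbb P_\iota$ be the law obtained by omitting the factor $\iota$. Since $\int\partial_i^2p'=0$,
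\[
\mathcal J(p')_{ii}=-\int p'\,\partial_i^2\log p'\le\frac1{100}+C\sum_\iota|L_\iota e_i|^2\,\frac{\mathbb P_\iota(|L_\iota z|>1/2)}{\mathbb P_\iota(|L_\iota z|\le1/2)}.
\]
By the Gaussian correlation inequality \cite{Roy}, the numerator is at most the corresponding Gaussian probability, which is $O(\|L_\iota\|_{\HS}^{10})$. Hence $\mathcal J(p')_{ii}\le1/100+O(c_0)$. Now apply (F1) in $\R^{2n}$ to the product of $p'$ with the density from (F2), and to the vectors $(e_i,e_i)$.
\end{proof}

\begin{theorem}\label{circle}
There is an absolute constant $C$ with the following property. For every nonempty finite set $\Lambda\subset\Z\setminus\{0\}$ and every integer $N\ge C|\Lambda|$ there are distinct points $x_1,\dots,x_N\in\R/2\pi\Z$ such that
\[
\sum_{j=1}^Ne^{\ii\lambda x_j}=0\qquad\text{for all }\lambda\in\Lambda.
\]
\end{theorem}

For the proof we assume $\Lambda=-\Lambda$ and put $\eps=|\Lambda|/N$, which is smaller than a suitable absolute constant. The constants implicit in $\lesssim$ are absolute and do not depend on $\eps$. We write $\br h=1+|h|$, and we work on the real line.

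We begin with the densities that replace the nodes. Put $q=2^{-1/102}$ and $b=1/(1-q)$, and let $\kappa$ be the density of $\sum_{n\ge0}\pm q^n$ with independent fair signs. It is the convolution of the uniform densities on $[-2q^l,2q^l]$ for $0\le l<102$. Hence $\kappa\in C^{100}(\R)$, and $\kappa$ is positive exactly on $(-b,b)$. A \emph{blob} with centre $x$ and scale $r$ is a probability density of the form
\[
\nu(x+rh)=r^{-1}\kappa(h)g(h),\qquad g\in H^{100}(-b,b),
\]
whose \emph{tilt} $\|g'\|_{H^{99}}$ is at most $\delta$. Note that $|g-1|\lesssim\delta$. Conditioning on the first sign splits a blob as
\begin{equation}\label{split}
\nu=p_+\nu^++p_-\nu^-,
\end{equation}
where $\nu^\pm$ has centre $x\pm r$, scale $qr$, and the function $g(\pm1+qh)/(2p_\pm)$ in place of $g$. Splitting multiplies the tilt by at most $q^{1/2}/(2p_\pm)$, and $2p_\pm=1+O(\delta)$. We fix $\delta$ so small that this factor is at most $q^{1/3}$ and that $1/2\le g\le3/2$.

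Put $r_t=q^t\pi/2$. A \emph{history of length $s$} consists of blobs $\nu_1^t,\dots,\nu_N^t$ of scale $r_t$ and tilt at most $\delta/2$, for $0\le t\le s$, whose supports satisfy $J_j^{t+1}\subset J_j^t$. At time $0$ all centres are $0$ and $g=1$, so each $\nu_j^0$ projects to Haar measure on the circle. We write
\[
J^t=\bigcup_jJ_j^t,\qquad\omega_t=\sum_j\nu_j^t,\qquad\sigma_t=\omega_{t+1}-\omega_t.
\]

Let $V$ be the complex span of the $e^{\ii\lambda x}$, $\lambda\in\Lambda$, with the norms $\|f\|_t^2=\int|f|^2\omega_t$. For integrable $u,v$ we write $u\equiv v$ if their Fourier transforms agree on $\Lambda$. Let $\dn u_t$ be the norm of the functional $f\mapsto\int f\bar u$ on $(V,\|\cdot\|_t)$, and let $R_tu\in V$ be its representative, so that $(R_tu)\,\omega_t\equiv u$. For a function $\chi$ on $\R$, called a \emph{symbol}, $P_\chi$ is the Fourier multiplier with this symbol, and $[\chi,x]$ is the class of those $u$ with $\hat u(\lambda)=\chi(\lambda)e^{-\ii\lambda x}$ on $\Lambda$. Thus
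\[
\int f\,\overline{[\chi,x]}=(P_{\bar\chi}f)(x),\qquad\dn{[\chi,x]}_0^2=\frac1N\sum_{\lambda\in\Lambda}|\chi(\lambda)|^2.
\]
Concentration near a frequency $c\in\R$ is measured by $D_{t,c}=r_t(-\ii\frac d{dx}-c)$ and
\[
\|f\|_{t,c,n}^2=\sum_{l=0}^n\|D_{t,c}^lf\|_t^2,\qquad\dn u_{t,c,n}^2=\sum_{l=0}^n\dn{D_{t,c}^lu}_t^2.
\]
Fix $0\le\varphi\in C_c^\infty(-1,1)$ with $\sum_{w\in\Z}\varphi(\cdot-w)^2=1$, so that $\varphi(0)=1$. Put
\[
a^t_{x,c}=[\varphi(r_t(\cdot-c)),x],\qquad k^t_{x,c}=R_ta^t_{x,c}.
\]

Finally we describe how $\Lambda$ looks at resolution $1/r_t$. Let
\[
\Phi_t(h)=(1+|r_th|^{1/2})^{-40},\qquad\rho_t(h)=\frac{|r_th|^{1/2}}{1+|r_th|^{1/2}},
\]
\[
\alpha_t(c)=\frac1N\sum_{\lambda\in\Lambda}\Phi_t(\lambda-c),\qquad\beta_t(c,c')=\frac1N\sum_{\lambda\in\Lambda}\Phi_t(\lambda-c)\rho_t(\lambda-c'),
\]
and $m_t(c)=\min_{c'}\beta_t(c,c')$. So $\alpha_t(c)\le\eps$ counts the frequencies near $c$, and $m_t(c)>0$ counts those that remain when one tight cluster is discounted. The function $\rho_t$ is subadditive, and $\Phi_t(h+h')\ge\Phi_t(h)\Phi_t(h')$. Hence moving $c$ by $h/r_t$ changes $\alpha_t(c)$, $\beta_t(c,c')$ and $m_t(c)$ by a factor $\lesssim\br h^{20}$.

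\begin{definition}
A history of length $s$ is \emph{regular} if $\omega_t\equiv0$ for $t\le s$ and the following holds for all $t<s$, $f\in V$, $x\in J^t$, $c\in\R$, $0\le l\le35$ and all smooth symbols $\chi$:
\begin{gather}
\Big|\int|f|^2\sigma_t\Big|\le\eps^{1/5}\|f\|_t^2,\tag{R1}\\
\dn{[\chi,x]}_{t+1}^2\le\dn{[\chi,x]}_t^2+\int\alpha_t(\tau)^{1/5}m_t(\tau)\sum_{n=0}^6|r_t^{-n}\chi^{(n)}(\tau)|^2\,r_t\,d\tau,\tag{R2}\\
\dn{r_t^l\sigma_t^{(l)}k^t_{x,c}}_{t,c,25}^2\le\beta_t(c,c).\tag{R3}
\end{gather}
\end{definition}

The history of length $0$ is regular. We now fix a regular history of length $s$ and show that it can be extended. We omit the time index when it equals $s$; Lemmas \ref{calculus} and \ref{atoms} apply at the earlier times as well. We write $x_j$ for the centre of $\nu_j$, and $\|F\|_{J_j}^2=r^{-1}\int_{J_j}|F|^2$. When $c$ is given, symbols are regarded as functions of $\xi=r(\lambda-c)$. For $t\le s$ put $L=r_t/r$. By (R1), the norms at times $t$ and $s$ differ by a factor of at most $L^{1/10}$. Also $\rho_t\le L^{1/2}\rho$ and $\beta_t\le L^{1/2}\beta$.

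\begin{lemma}\label{calculus}
For $f\in V$ and $c,c',h\in\R$ the following holds.
\begin{itemize}
\item[(a)] $\|f(\cdot+rh)\|\lesssim\br h\|f\|$ and $\|P_\chi f\|\lesssim\|\chi\|_{H^2(d\xi)}\|f\|$.
\item[(b)] $\sum_j\|f\|_{J_j}^2\lesssim\|f\|^2$ and $\sum_j\sup_{J_j}|f|^2\lesssim\|f\|_{c,1}^2$. If each $F_j$ is supported in $J_j$, then $\dn{r^{-1}\sum_jF_j}^2\lesssim\sum_j\|F_j\|_{J_j}^2$.
\item[(c)] $\|Ru\|_{c,n}\lesssim\dn u_{c,n}$ for $n\le99$.
\item[(d)] $|\int f\bar u|\lesssim\br{r(c-c')}^{-25}\|f\|_{c,25}\dn u_{c',25}$.
\end{itemize}
\end{lemma}

\begin{proof}
We show by induction on $s$ that $\|f(\cdot+h)\|^2\le2\|f\|^2$ for $|h|\le r$. This implies the first inequality in (b), because $\nu_j\gtrsim1/r$ on $[x_j-r,x_j+r]$. At time $0$ translations are isometries. For $t<s$ let $G_t(h)=\int|f(\cdot+h)|^2\sigma_t$. For $|h|\le r_t$, the induction hypothesis gives $|G_t(h)|\le2\eps^{1/5}\|f\|_t^2$ by (R1), and $|G_t'(h)|\lesssim r_t^{-1}\|f\|_t^2$ because $|\sigma_t'|\lesssim r_t^{-2}\sum_j1_{J_j^t}$. Taking the geometric mean of the two resulting bounds, we find for $|h|\le r$
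\[
\|f(\cdot+h)\|^2-\|f\|^2=\sum_{t<s}\big(G_t(h)-G_t(0)\big)\lesssim\eps^{1/10}\sum_{t<s}L^{-1/2+1/5}\|f\|^2.
\]
This closes the induction. For a longer translation we pass to the last time $t$ at which $r_t$ is at least its length, or to $t=0$ if there is none. This gives the first part of (a). The second follows by writing $P_\chi$ as an integral of translations. The rest of (b) follows from Sobolev's inequality and by duality.

For $k=Ru$ we apply $D_c^l$ to $k\omega\equiv u$ and obtain
\begin{equation}\label{leibniz}
(D_c^lk)\,\omega\equiv D_c^lu-\sum_{n=1}^l\binom ln(D_c^{l-n}k)\,D_0^n\omega.
\end{equation}
By (b) we have $\dn{fD_0^n\omega}\lesssim\|f\|$, so (c) follows by induction on $l$. This is the usual commutator argument for the inverse of a localized operator; compare \cite{Jaf}. For (d), expand the constant $(D_c-D_{c'})^{25}$ and let $D_{c'}$ act on $u$.
\end{proof}

The next lemma sums the increments in (R2). The exponent $1/5$ is what prevents the loss of a factor $\log|\Lambda|$.

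\begin{lemma}\label{atoms}
Let $x\in J$ and $c\in\R$, and suppose that $|\partial_\xi^n\chi|\le\br\xi^{-10}$ for $0\le n\le6$. Then $\dn{[\chi,x]}^2\lesssim\alpha(c)$. If $\chi$ vanishes at the frequency $c'$, then $\dn{[\chi,x]}^2\lesssim\beta(c,c')$. Moreover,
\begin{equation}\label{christoffel}
|f(x)|^2\lesssim\eps\|f\|^2\qquad\text{for all }f\in V.
\end{equation}
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{sum}
\sum_{t<s}\int\alpha_t(\tau)^{1/5}m_t(\tau)\,\Phi(\tau-c)\big(\rho(\tau-c')^2+L^{-1}\big)\,r_t\,d\tau\lesssim\beta(c,c').
\end{equation}
The lemma follows from this by summing (R2). Indeed, if $\chi$ vanishes at $c'$, then $|\chi(\tau)|^2\lesssim\Phi(\tau-c)\rho(\tau-c')^2$, and each derivative in (R2) gains a factor $L^{-1}$. For general $\chi$ we let $c'\to\infty$ in \eqref{sum}. For \eqref{christoffel} we take $\chi=1$, integrate this limiting inequality against $r\,dc$, and use $\int\alpha(c)\,r\,dc\lesssim\eps$.

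For $0\le h\le L$ we have
\begin{equation}\label{tail}
\int_{r_t|\tau-\lambda|\ge h}\Phi_t(\tau-\lambda)\Phi(\tau-c)\,r_t\,d\tau\lesssim\br h^{-19}\Phi(\lambda-c).
\end{equation}
To see this, use $\Phi(\tau-c)\lesssim\Phi(\lambda-c)$ where $|\tau-\lambda|\le\max(1/r,|\lambda-c|/2)$, and $\Phi_t(\tau-\lambda)\lesssim L^{-20}\Phi(\lambda-c)$ elsewhere. By \eqref{tail} with $h=0$, an integrand $L^{-3/4}\beta_t(\tau,c')\Phi(\tau-c)$ contributes $O(L^{-1/4}\beta(c,c'))$, which is summable over $t$. We call terms that are bounded by a multiple of this integrand \emph{harmless}. The term with $L^{-1}$ in \eqref{sum} is harmless.

Averaging the inequalities $m_t(\tau)\le\beta_t(\tau,\lambda)$ and using subadditivity gives
\begin{multline*}
\alpha_t(\tau)^{1/5}m_t(\tau)\le\frac{\alpha_t(\tau)^{-4/5}}{N^2}\sum_{\lambda,\lambda'}\Phi_t(\lambda-\tau)\Phi_t(\lambda'-\tau)\rho_t(\lambda-\lambda')\\
\le2\beta_t(\tau,c').
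\end{multline*}
Call a frequency \emph{far} if its distance from $\tau$ exceeds $L^{1/4}/r_t$. Let $\alpha'\le L^{-5}$ and $\beta'$ be the contributions of the far frequencies to $\alpha_t(\tau)$ and $\beta_t(\tau,c')$. The pairs with a far member contribute at most $2(\alpha')^{1/5}\beta_t(\tau,c')+2\beta'$ to the middle expression. The first term is harmless. The second has a summable contribution by \eqref{tail} with $h=L^{1/4}$.

For the other pairs we may assume $|\lambda-\tau|\le|\lambda'-\tau|$. Then $\rho(\tau-c')^2\le2\rho(\lambda-c')+2L^{-3/4}$, and the last summand gives a harmless term. Furthermore,
\[
\Phi(\tau-c)\lesssim\Phi(\lambda-c),\quad\Phi_t(\lambda'-\tau)\lesssim\Phi_t(\lambda'-\lambda),\quad\alpha_t(\tau)\ge\Phi_t(\lambda-\tau)\alpha_t(\lambda).
\]
Since $\int\Phi_t(\tau)^{1/5}r_t\,d\tau\lesssim1$, what remains of \eqref{sum} is at most a constant times
\[
\frac1N\sum_\lambda\Phi(\lambda-c)\rho(\lambda-c')\sum_{t<s}\alpha_t(\lambda)^{-4/5}\beta_t(\lambda,\lambda).
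\]
Now $\Phi_{t+1}-\Phi_t\gtrsim\Phi_t\rho_t$ and $\Phi_{t+1}\lesssim\Phi_t$. So the terms of the inner sum are $\lesssim\alpha_{t+1}(\lambda)^{1/5}-\alpha_t(\lambda)^{1/5}$, and this sum is bounded.
\end{proof}

We record two consequences. The symbol $\xi^l(\xi+\ii)^{-l-10}$ gives
\begin{equation}\label{point}
|D_c^lf(x)|\lesssim\beta(c,c)^{1/2}\|f\|_{c,l+10}\qquad(f\in V,\ x\in J,\ 1\le l\le25).
\end{equation}
If $F\in H^{35}(\R)$ is supported in $J_j$, then writing $r^{-1}F\equiv[\chi,x_j]$ with $\chi(\lambda)=r^{-1}\hat F(\lambda)e^{\ii\lambda x_j}$ gives
\begin{equation}\label{bump}
\dn{r^{-1}F}_{c,25}^2\lesssim\alpha(c)\sum_{l=0}^{35}\|D_c^lF\|_{J_j}^2.
\end{equation}
Here $\alpha(c)$ can be replaced by $\beta(c,c)$ if $\hat F(c)=0$.

The kernel $k_{x,c}$ has norm $\lesssim\alpha(c)^{1/2}$. If a tight cluster at $c$ dominates, it is much closer than that to a pure oscillation.

\begin{lemma}\label{kernel}
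Let $c\in\R$. For $x\in J$ and $1\le l\le35$ we have $\|D_c^lk_{x,c}\|\lesssim\beta(c,c)^{1/2}$. Moreover, there are vectors $U_x,U'_x$ of norm $\lesssim\beta(c,c)^{1/2}$ in a Hilbert space such that $(D_ck_{x,c})(x')$ is the inner product of $U_x$ and $U'_{x'}$ for all $x,x'\in J$.
\end{lemma}

\begin{proof}
We drop $x$ and $c$ from the notation. The differences
\[
d_t=k^{t+1}-k^t=R_{t+1}\big(a^{t+1}-a^t-\sigma_tk^t\big)
\]
satisfy $\|d_t\|_{t+1,c,25}\lesssim\beta_t^{1/2}\le L^{1/4}\beta^{1/2}$, by Lemma \ref{calculus}(c), Lemma \ref{atoms} and (R3). Summing a geometric series gives $\|k-k^t\|_t\lesssim L^{1/4}\beta^{1/2}$. Hence (R3) and Lemma \ref{calculus}(b) yield
\[
\dn{r^l\sigma_t^{(l)}k}\lesssim L^{-l+1/10+1/4}\beta^{1/2}\qquad(1\le l\le35).
\]
We have $\omega_0^{(l)}k\equiv0$, so summing over $t$ gives $\dn{kD_0^l\omega}\lesssim\beta^{1/2}$. Also $\dn{D_c^la}\lesssim\beta^{1/2}$ by Lemma \ref{atoms}. The first assertion now follows from \eqref{leibniz} by induction on $l$.

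For the second, write $k=k^0+\sum_{t<s}d_t$. By \eqref{point} at time $t+1$, the number $(D_cd_t)(x')$ is $r/r_{t+1}$ times an inner product of two vectors of norm $\lesssim\beta_t^{1/2}$. One of them is $d_t$, which depends only on $x$, and the other depends only on $x'$. The initial term has the same form, with $r/r_0$ and $\beta_0$, because
\[
(D_ck^0)(x')=\frac r{r_0}\cdot\frac1N\sum_\lambda r_0(\lambda-c)\,\varphi(r_0(\lambda-c))\,e^{\ii\lambda(x'-x)}.
\]
Take the direct sum and use $\sum_{t\le s}L^{-1}\beta_t\lesssim\beta$.
\end{proof}

We can now say which changes of $\omega$ are allowed. Let $H$ be the Hilbert space of real functions in $H^{100}(\R)$ with support in $[-b,b]$ and integral zero. For $y\in H^N$ put
\[
S_y(x)=\sum_{j=1}^Nr^{-1}y_j\big((x-x_j)/r\big).
\]
For $w\in\Z$ let $c_w=w/r$, $\alpha_w=\alpha(c_w)$ and $m_w=m(c_w)$; from here on a subscript $w$ refers to such a frequency window. Choose $c_w^*$ with $\beta(c_w,c_w^*)=m_w$, and put $\xi_w=r(c_w^*-c_w)$. Fix a real $\tilde\varphi\in C_c^\infty(-3,3)$ which equals $1$ on $[-2,2]$. In the variable $\xi=r(\lambda-c_w)$ define
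\[
\chi_w=\tilde\varphi(\xi)\frac{\xi-\xi_w}{\br{\xi_w}},\qquad g_{i,w,n}=R[\chi_w,x_i+nr],\qquad k_{i,w}=k_{x_i,c_w^*}
\]
for $1\le i\le N$ and $n\in\Z$. Since $\chi_w$ vanishes at $c_w^*$, Lemmas \ref{calculus} and \ref{atoms} give
\begin{equation}\label{small}
\|g_{i,w,n}\|_{c_w,35}\lesssim\br n\,m_w^{1/2}.
\end{equation}
We call $y$ \emph{admissible} if for all $f\in V$, all $i,w,n$, and $0\le l\le35$,
\begin{align}
\Big|\int|f|^2S_y\Big|&\le\eps^{1/4}\|f\|^2,\tag{A0}\\
\dn{r^lS_y^{(l)}g_{i,w,n}}_{c_w,25}&\le\br n^2\alpha_w^{1/4}m_w^{1/2},\tag{A1}\\
\dn{r^lS_y^{(l)}k_{i,w}}_{c_w,25}&\le\alpha_w^{1/4}m_w^{1/2}\quad\text{if }|\xi_w|\le1,\tag{A2}\\
\Big|\int|k_{i,w}|^2S_y\Big|&\le\alpha_w^{1/4}m_w\quad\text{if }|\xi_w|\le1.\tag{A3}
\end{align}

\begin{lemma}\label{cost}
Let $T$ be a linear map from a Euclidean coordinate space to $H^N$ with $\|T\|\lesssim1$. Then the admissibility of $Tz$ is a system of constraints on $z$ as in Lemma \ref{round}, for which the numbers \eqref{four} are $\lesssim\eps^{1/4}$.
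\end{lemma}

\begin{proof}
We use that the inclusion of $H$ in $H^{99}$ is Hilbert--Schmidt. Condition (A0) bounds the norm of the symmetric operator $X_yf=R(fS_y)$ on the real functions in $V$. By Lemma \ref{calculus}(b) we have $\|X_yf\|^2\lesssim\sum_j\|y_j\|_H^2\|f\|_{J_j}^2$. Summing over an orthonormal basis and using \eqref{christoffel}, we get $\|X_y\|_{\HS}^2\lesssim\eps\|y\|^2$. If only the component $y_j$ is nonzero, then \eqref{christoffel} gives $\|X_yf\|^2\lesssim\eps\|y_j\|_{L^2}^2\|f\|_{J_j}^2$. Hence $\|\sum_eX_e^2\|\lesssim\eps$, where $e$ runs through an orthonormal basis of $H^N$. Also $\sum_iX_{Te_i}^2\le\|T\|^2\sum_eX_e^2$. So the matrices $A_i=\eps^{-1/4}X_{Te_i}$ are as required.

Now fix $w$, $n$, $l$ and one of the conditions (A1), (A2), (A3), and drop the index $w$ from $c_w,c_w^*,\alpha_w,m_w$. Let $L_iy$ be the linear expression on the left of the condition, divided by $\br nm^{1/2}$, $m^{1/2}$ or $m$, respectively. We claim that
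\begin{equation}\label{two}
\sum_j\|L_i\|_{(j)}^2\lesssim\alpha,\qquad\sum_i|L_iy|^2\lesssim\sum_j\|y_j\|^2.
\end{equation}
Here the components $y_j$ are normed in $C^{70}$, and $\|L_i\|_{(j)}$ is the norm of $L_i$ on the $j$-th component. Given \eqref{two}, the normalized constraints belonging to $w$ have Hilbert--Schmidt norm $\lesssim\alpha_w^{1/4}$, and the squared norms of their values at a unit vector sum to $O(\alpha_w^{-1/2})$. The last number in \eqref{four} is then $\lesssim\sum_w\alpha_w^2\lesssim\eps^2$, which proves the lemma. Since $r^lS_y^{(l)}=S_{y^{(l)}}$, it suffices to prove \eqref{two} for $l=0$, with the norm of $C^{35}$.

Let $\sum_i|z_i|^2=1$ and $u=\sum_iz_i[\chi,x_i+nr]$, where either $\chi=\chi_w$, or $\chi=\varphi(\xi-\xi_w)$ and $|\xi_w|\le1$. Lemma \ref{calculus}(a)--(c) gives
\begin{equation}\label{bessel}
\Big|\int f\bar u\Big|\lesssim\br n\|P_\chi f\|_{c,1}\quad(f\in V),\qquad\|Ru\|_{c,35}\lesssim\br n.
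\end{equation}

\emph{Condition \textup{(A1)}.} The first inequality in \eqref{two} follows from \eqref{bump}, \eqref{small} and Lemma \ref{calculus}(b). By the same lemma, the second follows from
\[
\sum_i|D_c^lg_{i,w,n}(x)|^2\lesssim\br n^2m\qquad(x\in J,\ 0\le l\le25).
\]
So we have to show $|D_c^lRu(x)|\lesssim\br nm^{1/2}$ for $u$ as above with $\chi=\chi_w$. The symbol $(\xi^l-\xi_w^l\varphi(\xi-\xi_w))(\xi+\ii)^{-35}$ vanishes at $c^*$. Hence Lemma \ref{atoms} and \eqref{bessel} give
\[
\Big|D_c^lRu(x)-\xi_w^l\int(Ru)\,\overline{a_{x,c^*}}\Big|\lesssim\br nm^{1/2}.
\]
The last integral has modulus $|\int k_{x,c^*}\bar u|\lesssim\br n\|P_{\chi_w}k_{x,c^*}\|_{c,1}$. We divide $\chi_w$ by $\xi-\xi_w$ if $|\xi_w|\le4$, and by $(\xi-\xi_w)^{35}$ otherwise. Then Lemmas \ref{calculus}(a) and \ref{kernel} show that
\[
\|P_{\chi_w}k_{x,c^*}\|_{c,1}\lesssim\br{\xi_w}^{-35}\beta(c^*,c^*)^{1/2}\lesssim\br{\xi_w}^{-25}m^{1/2},
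\]
as needed.

\emph{Condition \textup{(A2)}.} Here $\beta(c^*,c^*)\lesssim m$, and the norms centred at $c$ and at $c^*$ are equivalent. Write $k_i=k_{i,w}$ and $D=D_{c^*}$. By Lemmas \ref{calculus}, \ref{atoms} and \ref{kernel},
\begin{equation}\label{rows}
\sum_j\sup_{J_j}|k_i|^2\lesssim\alpha,\qquad\sum_j\|D^lk_i\|_{J_j}^2\lesssim m\quad(1\le l\le35).
\end{equation}
By \eqref{bessel}, Lemma \ref{calculus}(b) and \eqref{point}, for $|h|\le b$ and $x\in J$,
\begin{equation}\label{columns}
\big\|\big(k_i(x_j+rh)\big)_{i,j}\big\|_{\ell^2\to\ell^2}\lesssim1,\qquad\sum_i|D^lk_i(x)|^2\lesssim m\quad(1\le l\le25).
\end{equation}
On $J_j$ write $k_i=k_i(x_j)e^{\ii c^*(\cdot-x_j)}+F_{ij}$. Then $\|F_{ij}\|_{J_j}\lesssim\|Dk_i\|_{J_j}$, and $D^lF_{ij}=D^lk_i$ for $l\ge1$. The first summands contribute $\sum_jk_i(x_j)v_j$ to $S_yk_i$, where $v_j(x_j+rh)=r^{-1}e^{\ii c^*rh}y_j(h)$. Since $\int y_j=0$, the remark after \eqref{bump} gives $\dn{v_j}_{c,25}\lesssim m^{1/2}\|y_j\|$. So this part satisfies \eqref{two}, by the first inequalities in \eqref{rows} and \eqref{columns}. For the part coming from the $F_{ij}$, combine \eqref{bump} with the second inequality in \eqref{rows}, and Lemma \ref{calculus}(b) with the second inequality in \eqref{columns}.

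\emph{Condition \textup{(A3)}.} Let $Y_j$ be the primitive of $y_j$ supported in $[-b,b]$. Integration by parts gives
\[
\int|k_i|^2S_y=2\operatorname{Im}\int_{-b}^b\sum_j\big(\overline{k_i}\,Dk_i\big)(x_j+rh)\,Y_j(h)\,dh.
\]
By Lemma \ref{kernel} we have $|Dk_i|\lesssim m$ on $J$, so \eqref{rows} gives the first inequality in \eqref{two}. Entrywise multiplication by a matrix of inner products of vectors of norm $\lesssim m^{1/2}$ multiplies operator norms by at most $O(m)$. By Lemma \ref{kernel} and \eqref{columns}, the matrix $((\overline{k_i}Dk_i)(x_j+rh))_{i,j}$ therefore has norm $\lesssim m$. This gives the second inequality.
\end{proof}

\begin{lemma}\label{extend}
If an extension of the history to length $s+1$ has $\sigma_s=S_y$, where $y$ is a sum of four admissible vectors, then \textup{(R1)--(R3)} hold for $t=s$.
\end{lemma}

\begin{proof}
Condition (R1) follows from (A0). Let $x\in J_i$, let $\chi$ be a smooth symbol, and let $B_w$ be its $C^5$ norm on $|\xi|\le1$, where $\xi=r(\lambda-c_w)$. Then $k=R[\chi,x]$ is the finite sum of the functions $k_w=R[\zeta_w,x_i]$, where $\zeta_w=\chi e^{-\ii\lambda(x-x_i)}\varphi(\xi)^2$.

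Let $z_w$ be the value of $\zeta_w$ at $c_w^*$. Then $|z_w|\le B_w$, and $z_w=0$ unless $|\xi_w|\le1$. The symbol $\zeta_w-z_w\varphi(\xi-\xi_w)$ vanishes at $c_w^*$. Hence it equals $\chi_w$ times a function supported in $[-2,2]$ whose $C^4$ norm is $\lesssim B_w$. Expanding this function in a Fourier series on $[-\pi,\pi]$, we obtain
\[
k_w=z_wk_{i,w}+g_w,\qquad g_w=\sum_nb_ng_{i,w,n},\qquad|b_n|\lesssim\br n^{-4}B_w.
\]
By \eqref{small}, (A1) and (A2), with $F$ denoting either summand of $k_w$,
\begin{equation}\label{pieces}
\|g_w\|_{c_w,25}\lesssim B_wm_w^{1/2},\qquad\dn{r^l\sigma^{(l)}F}_{c_w,25}\lesssim B_w\alpha_w^{1/4}m_w^{1/2}.
\end{equation}
For $\chi=\varphi(r(\cdot-c))$ only windows with $|c_w-c|\le2/r$ occur. They have $m_w\lesssim\beta(c,c)$, and $\alpha_w\le\eps$. This proves (R3).

For (R2) we start from $[\chi,x]\equiv k\omega_{s+1}-k\sigma$, which gives
\[
\dn{[\chi,x]}_{s+1}^2-\dn{[\chi,x]}^2=-\int|k|^2\sigma+\dn{k\sigma}_{s+1}^2.
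\]
Put $E_w^2=B_w^2\alpha_w^{1/4}m_w$. By (R1), Lemma \ref{calculus}(c),(d) and \eqref{pieces}, the last term is $\lesssim\sum_{w,w'}\br{w-w'}^{-25}E_wE_{w'}$.

In $\int|k|^2\sigma$ we expand both factors. We claim that each product of a summand of $k_w$ and a summand of $k_{w'}$ contributes at most a constant times
\begin{equation}\label{pair}
\br{w-w'}^{-15}B_wB_{w'}\alpha_w^{1/4}m_w,
\end{equation}
possibly with $w$ and $w'$ interchanged. If one of the summands is $g_{w'}$, this follows from Lemma \ref{calculus}(d), \eqref{pieces} and $m_{w'}\lesssim\br{w-w'}^{20}m_w$. It remains to pair $k_{i,w}$ with $k_{i,w'}$, where $|\xi_w|,|\xi_{w'}|\le1$. Write
\[
k_{i,w'}=\varphi\big(r(c_w^*-c_{w'}^*)\big)\,k_{i,w}+g.
\]
The first term occurs only for $|w-w'|\le3$, and it is handled by (A3). The symbol belonging to $g$ vanishes at $c_w^*$ and is supported within $3/r$ of $c_{w'}$. Hence $\|g\|_{c_{w'},25}^2\lesssim\beta(c_{w'},c_w^*)\lesssim\br{w-w'}^{20}m_w$, and $g$ is treated like $g_{w'}$.

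The quantity \eqref{pair} is $\lesssim\br{w-w'}^{-5/2}E_wE_{w'}$. So the whole increment is $\lesssim\sum_wE_w^2$. By Sobolev's inequality on each window, this is at most $O(\eps^{1/20})$ times the integral in (R2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{circle}]
We extend the given regular history by one step. By \eqref{christoffel}, the quadratic forms $\int|f|^2\nu_j$ have trace $\lesssim\eps$, and their sum is $\|f\|^2$. Lemma \ref{round}, applied to three times these forms, gives a partition of $\{1,\dots,N\}$ into sets $I,I'$, each of which carries at least $\frac13\|f\|^2$ for every $f\in V$. This is a partition of Kadison--Singer type, compare \cite{MSS}. We split the blobs in $I$ and let those in $I'$ absorb the error.

Fix $\gamma\in C_c^\infty(-b,b)$ with $0\le\gamma\le\kappa$ and $\sup(\kappa-\gamma)$ smaller than a suitable absolute constant. Let $\gamma_j$ be obtained from $\gamma$ by the translation and scaling that belong to the blob $j$, and put $\Gamma=\sum_{j\in I'}\gamma_j$. By Lemma \ref{calculus}(b), the form $\int|f|^2\Gamma$ is equivalent to $\|f\|^2$. For this it is enough that the blobs in $I'$ carry $\frac14\|f\|^2$.

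For $i\in I$, use \eqref{split} and put $\theta_i=p_+-p_-$. Then $\nu_i^\pm=\nu_i+(\pm1-\theta_i)\,ru_i'$, where $u_i$ is supported in $J_i$ and $ru_i'=(\nu_i^+-\nu_i^-)/2$. For $z\in\R^I$ let $u_z=\sum_iz_iu_i$, and let $f_z\in V$ be the real function with $f_z\Gamma\equiv u_z$. The proof of Lemma \ref{calculus}(c) applies to the smooth weight $\Gamma$. Together with Lemma \ref{calculus}(b) it gives
\[
\|f_z\|_{0,101}\lesssim\dn{u_z}_{0,101}\lesssim|z|,
\]
where the first subscript is the frequency $c=0$. Define $T,T':\R^I\to H^N$ so that $Tz$ describes the changes $z_iru_i'$ of the blobs $i\in I$, and $T'z$ describes the changes $-r(f_z\gamma_j)'$ of the blobs $j\in I'$. Then $\|T\|,\|T'\|\lesssim1$, and
\[
S_{Tz}+S_{T'z}=r(u_z-f_z\Gamma)'\equiv0.
\]
By \eqref{christoffel}, the restriction of $V$ to $J_j$ has Hilbert--Schmidt norm $\lesssim\eps^{1/2}$. Hence so does $z\mapsto(T'z)_j$. For the constraints $\|(T'z)_j\|_H\le\eps^{1/4}$, the last two numbers in \eqref{four} are therefore $\lesssim\eps^{1/4}$.

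We apply Lemma \ref{round} to these constraints and to the two systems that Lemma \ref{cost} gives for $T$ and $T'$, with the matrices in block diagonal form. It yields $z\in\{-1,1\}^I-\theta$ such that $Tz$ and $T'z$ are admissible and $\|(T'z)_j\|_H\le\eps^{1/4}$ for all $j$. With this choice every blob in $I$ is replaced by one of its two parts. The tilt of a blob in $I'$ grows by $O(\eps^{1/4})$, because $\kappa$ is positive on the support of $\gamma$.

By (A0) for $Tz$, the new blobs in $I$ still carry at least $\frac14\|f\|^2$. So we can repeat the construction with the roles of $I$ and $I'$ interchanged, keeping the norms and the notion of admissibility of time $s$. Afterwards every blob has been split once and corrected once. It has scale $r_{s+1}$ and tilt at most $q^{1/3}\delta/2+O(\eps^{1/4})\le\delta/2$. We have $\omega_{s+1}\equiv\omega_s\equiv0$, and by Lemma \ref{extend} the extended history is regular.

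We continue indefinitely. The intervals $J_j^s$ shrink to points $x_j$, and
\[
\sum_{j=1}^Nf(x_j)=\lim_{s\to\infty}\int f\omega_s=0\qquad\text{for all }f\in V.
\]

It remains to make the points distinct. If $f\in V$ vanishes at all $x_j$, then $\|f\|_s=O(q^s)$. But $\|f\|_s\ge q^{s/10}\|f\|_0$, so $f=0$. Differentiation is a bijection of $V$. Hence the equations of the theorem have a differential of full rank at our solution, and they define a manifold near it. Its normal space at the solution consists of the vectors $(f(x_j))_j$ with real $f\in V$. If $x_i=x_j$ modulo $2\pi$ and $i\neq j$, then $e_i-e_j$ is not of this form. So each coincidence defines a hypersurface in the manifold, and there are nearby solutions without coincidences.
\end{proof}

\begin{example}
Let $\Lambda=\{1,\dots,M\}$. If the first $M$ power sums of $N\le M$ complex numbers vanish, then all these numbers are zero, by Newton's identities. Hence $N\ge M+1$ is necessary, and Theorem \ref{circle} is optimal up to the value of $C$.
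\end{example}

Since Theorem \ref{circle} does not depend on the size of the frequencies, it contains the case of several variables.

\begin{theorem}\label{torus}
Let $d\ge1$, and let $W$ be a translation invariant space of continuous functions on $\T^d=(\R/2\pi\Z)^d$ of finite dimension $M\ge1$. For every $N\ge CM$ there is a design for $W$ and Haar measure that consists of $N$ distinct points. The constant $C$ is the one from Theorem \ref{circle}; in particular it does not depend on $d$.
\end{theorem}

\begin{proof}
The complexification of $W$ is spanned by $M$ characters $e^{\ii k\cdot x}$, and we may assume that not all $k$ are zero. Put $a=(1,B,\dots,B^{d-1})$, with an integer $B$ so large that $k\cdot a\ne0$ for the nonzero ones. Apply Theorem \ref{circle} to the set of these integers $k\cdot a$, and take the nodes $x_ja$.
\end{proof}

\begin{corollary}
Let $Q\subset\Z^d$ be finite and nonempty. For every $N\ge C|Q-Q|$ there are $x_1,\dots,x_N\in\T^d$ such that
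\[
\int_{\T^d}|f|^2\,d\mu=\frac1N\sum_{j=1}^N|f(x_j)|^2
\]
for all trigonometric polynomials $f$ with frequencies in $Q$, where $\mu$ is the Haar probability measure.
\end{corollary}

\begin{proof}
The frequencies of $|f|^2$ lie in $Q-Q$.
\end{proof}

\begin{remark}
In particular, $C|Q|^2$ equally weighted nodes always suffice in the corollary, whereas Kane's theorem gives $O(|Q|^4)$. For suitable sets $Q$ the order $|Q|^2$ is necessary even with arbitrary weights, see \cite[Section 3.5]{DPTT}.
\end{remark}

\begin{remark}
The proof is an existence proof, and the constant $C$ it gives is very large. We do not settle Kane's conjecture for non-abelian groups. Commutativity enters through the frequency windows: the quantities $\alpha_t$ and $m_t$ are the same for all nodes, and Lemma \ref{cost} depends on this.
\end{remark}

\end{document}
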